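\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sobolev stability of supersonic boundary layers]{Sobolev stability of supersonic boundary layers below the Mack threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In incompressible and subsonic flow, Tollmien--Schlichting waves destabilize even concave boundary layers, and stability in the inviscid limit has required Gevrey or analytic data. We show that supersonic flow is different. For the two-dimensional Navier--Stokes--Fourier equations with the no-slip condition, we consider supersonic shear layers with increasing local Mach number. Such a layer has no Tollmien--Schlichting waves. If it has neither a generalized inflection point nor the relative supersonic region that carries the Mack modes, then it is linearly and nonlinearly stable in Sobolev spaces, with a polynomial loss in the Reynolds number. This includes the compressible Blasius profile in an explicit range of Mach numbers and wall temperatures.
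\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical background}
Three linear mechanisms are known to start transition in a compressible boundary layer. The first is inviscid and is tied to a generalized inflection point, that is, a critical point of the product of density and shear (Lees and Lin \cite{LL}). The second is acoustic. Sound is trapped where the gas near the wall is supersonic relative to the wave, and this produces the Mack modes \cite{Mack}. Masmoudi, Wang, Wu and Zhang \cite{MWWZ2} gave a mathematical construction of such modes for the linearized Euler equations. The third mechanism is viscous and produces the Tollmien--Schlichting (T--S) waves. They were constructed by Grenier, Guo and Nguyen \cite{GGN} for incompressible flow, and in \cite{YZ,MWWZ1} for subsonic isentropic flow.

These instabilities determine the function spaces in which Prandtl's theory can hold. Its expansion is valid for analytic data \cite{SC,WWZ}. Around inviscidly unstable profiles it fails in Sobolev spaces \cite{Gr,GN}. Concavity excludes the inviscid modes but not the T--S waves, so the stability theorems of G\'erard-Varet, Maekawa and Masmoudi \cite{GMM1,GMM2} need Gevrey-$3/2$ data. Sobolev stability is known for steady problems \cite{GM,GW}, and in the presence of a magnetic field \cite{LXY}. To our knowledge it is not known for general time-dependent perturbations of any no-slip layer of order one amplitude in an ordinary fluid.

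Formal asymptotics indicate that two-dimensional T--S waves disappear in a supersonic stream; see Smith \cite{Smith}, and the earlier work of Lees \cite{Lees} on stabilization by cooling. This prediction is part of the motivation for the inviscid model of \cite{MWWZ2}. It raises a natural question: \emph{if the inflectional and the acoustic mechanisms are both absent, is a supersonic boundary layer stable?} We give a positive answer for the full viscous, heat-conducting, nonlinear equations.

\subsection{Problem and main results}
In the half-plane $(x,y)\in\mathbb R\times\mathbb R_+$ we consider an ideal gas at Reynolds number $\e^{-2}$ and Mach number $M$:
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\varrho+\dv(\varrho\mathbf V)=0,\\
&\varrho(\partial_t+\mathbf V\cdot\nabla)\mathbf V+\gamma^{-1}M^{-2}\nabla(\varrho\Theta)=\e^2\dv\mathbb S+F^\e,\\
&\varrho(\partial_t+\mathbf V\cdot\nabla)\Theta+(\gamma-1)\varrho\Theta\dv\mathbf V
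=\gamma\e^2\big(\dv(\kappa\nabla\Theta)+(\gamma-1)M^2\,\mathbb S:\nabla\mathbf V\big)+H^\e .
\end{aligned}\right.
\end{equation}
Here $\gamma>1$ and $\mathbb S[\mathbf V]=\mu(\nabla\mathbf V+\nabla\mathbf V^T-\dv\mathbf V\,I)+\zeta\dv\mathbf V\,I$. The coefficients $\mu,\zeta,\kappa$ are arbitrary smooth positive functions of $\Theta$. The basic flow is
\[
(\varrho,\mathbf V,\Theta)=(\rho,(U,0),T)(y/\e),\qquad \rho=1/T .
\]
As in \cite{GMM1,YZ,MWWZ1}, it is kept steady by fixed sources, namely
\[
F^\e=-(\mu U')'\,\mathbf e_1,\qquad H^\e=-\gamma\big((\kappa T')'+(\gamma-1)M^2\mu U'^2\big),
\]
evaluated at $y/\e$. At the wall $\mathbf V=0$, and either $\Theta=T(0)$ or $\partial_y\Theta=0$. In the second case we assume $T'(0)=0$.

Let $k(Y)=(1+Y)^\sigma$, where $\sigma=0$ for exponential tails and $\sigma=1$ for Gaussian tails. The structure assumptions, on $Y\ge0$, are the following.
\begin{itemize}
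\item[(H1)] $U(0)=0$, $U<1$, $T>0$, $T(\infty)=1$, $U'\sim k(1-U)$, and $|U^{(j)}|+|T^{(j)}|\le C_jk^{j-1}U'$ for $j\ge1$.
\item[(H2)] The local Mach number $MU/\sqrt T$ increases: $2TU'-UT'\gtrsim U'$.
\item[(H3)] There is no generalized inflection point: $-(\rho U')'\gtrsim kU'$.
\item[(H4)] The flow is subsonic relative to the free stream: $M(1-U)<\sqrt T$.
\end{itemize}
Condition (H4) says that for no phase speed $c\le1$ is there a region where $M(c-U)\ge\sqrt T$. This is the region that carries the unstable modes of \cite{Mack,MWWZ2}.

We write $w$ for the perturbation of $(\varrho,\mathbf V,\Theta)$ and $\mathcal L_\e$ for the linearized operator.

\begin{theorem}[General monotone flow]\label{thm:main}
Let $M>1$ and assume \textup{(H1)--(H4)}. There are $N,\Lambda,\e_0>0$ such that the following hold for $0<\e\le\e_0$, with $\Lambda_\e=\Lambda|\log\e|^\sigma$.
\begin{enumerate}
\item For all $t\ge0$, $\ \|e^{t\mathcal L_\e}\|_{L^2\to L^2}\le\e^{-N}e^{\Lambda_\e t}$.
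\item Let $t_*>0$. Let $w_0\in H^2$ satisfy the boundary conditions and $\|w_0\|_{H^2}\le\e^{2N}e^{-\Lambda_\e t_*}$. Then \eqref{NSF} has a unique strong solution on $[0,t_*]$ with initial perturbation $w_0$, and
\[
\|w(t)\|_{H^2}\le\e^{-N}e^{\Lambda_\e t}\|w_0\|_{H^2},\qquad 0\le t\le t_* .
\]
\end{enumerate}
\end{theorem}

Thus, on a fixed time interval, a Sobolev perturbation of size $\e^K$ with $K$ large stays of size $\e^{K-C}$. In contrast, T--S waves grow like $\exp(Ct\e^{-1/2})$ and inviscid modes like $\exp(Ct\e^{-1})$.

The phase speed of a T--S wave tends to zero with $\e$. The next theorem excludes such waves at every supersonic Mach number, whether or not Mack modes are present.

\begin{theorem}[Absence of T--S waves]\label{thm:TS}
Let $M>1$ and assume only \textup{(H1)} and \textup{(H2)}. There are $d_0,\Lambda,\e_0>0$ such that, for $\e\le\e_0$, the linearized system has no nonzero solution $e^{i\al(x-ct)/\e}\,\hat w(y/\e)$ with $\hat w\in L^2$, $\al>0$, $|c|\le d_0$ and growth rate $\al\Im c/\e\ge\Lambda|\log\e|^\sigma$.
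\end{theorem}

The compressible Blasius profile (linear viscosity law, Prandtl number one) with wall temperature $T_w>0$ is
\begin{equation}\label{Blasius}
U=\mathsf f'(\xi),\quad T=T_w+(1+b-T_w)U-bU^2,\quad Y=\int_0^\xi T\,d\xi',\quad b=\tfrac{\gamma-1}2M^2,
\end{equation}
where $\mathsf f'''+\mathsf f\mathsf f''=0$, $\mathsf f(0)=\mathsf f'(0)=0$ and $\mathsf f'(\infty)=1$.

\begin{theorem}[Blasius flow]\label{thm:Blasius}
Theorem \ref{thm:TS} applies to \eqref{Blasius} for all $M>1$ and $T_w>0$. Theorem \ref{thm:main} applies whenever $1<M^2<T_w<1+b-b^2$.
\end{theorem}

For $\gamma=1.4$ this range of $T_w$ is nonempty when $1<M\le1.08$.

\begin{remark}\label{rem:examples}
Theorem \ref{thm:main} has examples at every $M>1$: take $T$ as in \eqref{Blasius} with $T_w>M^2$, and $U'=(1-U)T$. For the insulated wall $T=1+b(1-U^2)$ of \cite{MWWZ2}, with $\gamma<3$ and $U=1-e^{-Y}$, it applies in the range $1<M^2<2/(3-\gamma)$. In both cases $\sigma=0$, so the growth rate is bounded uniformly in $\e$.
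\end{remark}

\begin{remark}
The proof is by compactness and does not give the value of $N$. The results concern steady parallel layers and two-dimensional perturbations; oblique T--S waves are expected in three dimensions \cite{Smith}. We do not prove here that \textup{(H4)} is necessary, although \cite{Mack,MWWZ2} indicate that it is.
\end{remark}

\subsection{Notations}
We write $\|\cdot\|$ and $\|\cdot\|_J$ for $L^2$ norms, and $\langle z\rangle=1+|z|$. Constants $C$, and those implied by $\lesssim$ and $\sim$, do not depend on $\e$ or on the frequencies. The symbol $O(u,\theta,\dots)$ stands for a linear combination of its arguments with bounded coefficients. Most of the proof concerns sequences with $\e\to0$. We omit the index and pass to subsequences freely, and a star marks a limit. A quantity is \emph{negligible} if it is smaller than every power of $\e$.

\section{Main ideas and sketch of proof}

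\subsection{The resolvent equation}
We divide $t,x,y$ by $\e$ and consider modes $e^{\lambda t+i\al x}$, so that $\nabla=(i\al,\partial_y)$. Let $\bu=(u,v)$, $M\theta$ and $p$ be the perturbations of $\mathbf V$, $\Theta$ and $\varrho\Theta/(\gamma M^2)$. Put
\[
D=\lambda+i\al U,\quad Q=\rho U',\quad G=T'/M,\quad \mu_1=M\mu_TU',\quad s=\rho\theta-(\gamma-1)Mp,
\]
where $\mu_T=d\mu/dT$. We identify $w$ with $(p,\bu,\theta)$. After a bounded invertible recombination of its rows, the resolvent equation reads
\begin{equation}\label{lin}
\left\{\begin{aligned}
&M^2Dp+\dv\bu=M(Ds+\rho Gv)+f_0,\\
&\rho D\bu+Qv\,\mathbf e_1+\nabla p=\e\dv\Sigma+(f_1,f_2),\\
&Ds+\rho Gv=\e h+f_3,
\end{aligned}\right.
\end{equation}
where
\[
\Sigma=\mathbb S[\bu]+\mu_1\theta(\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1),\qquad
h=\Delta(\kappa\theta)+(\gamma-1)MU'\big(2\mu(u'+i\al v)+\mu_1\theta\big).
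\]
Solutions have $p\in H^1$ and $(\bu,\theta)\in H^2$. They satisfy $\bu(0)=0$, and $\theta(0)=0$ or $(\kappa\theta)'(0)=0$. The main step of the paper is the following estimate.

\begin{theorem}\label{thm:res}
Let $M>1$ and assume \textup{(H1)} and \textup{(H2)}. There are $N,\Lambda,d_0,\e_0>0$ such that every solution of \eqref{lin} with $\e\le\e_0$, $\al\in\mathbb R$, $\Re\lambda\ge\Lambda\e|\log\e|^\sigma$ and $|\lambda|\le d_0|\al|$ satisfies
\[
\|w\|\le\e^{-N}\|f\| .
\]
If \textup{(H3)} and \textup{(H4)} also hold, the restriction $|\lambda|\le d_0|\al|$ can be dropped.
\end{theorem}

For $\al>0$ we set $\lambda=-i\al c$, $c_i=\Im c$, $W=U-c$ and $\nu=\e/\al$. We also set
\begin{gather*}
\psi=\frac v{i\al},\qquad \mathsf d=u+\psi',\qquad \mathsf b=Ws+\rho G\psi,\\
\Pi=p-i\nu\al^2(\mu+\zeta)\mathsf d,\qquad \omega=\mu(u'+\al^2\psi)+\mu_1\theta .
\end{gather*}
Then \eqref{lin} becomes
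\begin{align}
\rho Wu+Q\psi+\Pi&=-i\nu\omega'+2i\nu\al^2\mu'\psi+f_1/(i\al),\label{L1}\\
\Pi'&=\al^2\rho W\psi-i\nu\al^2(\omega+2\mu'u-2\mu_1\theta)+f_2,\label{L2}\\
\mathsf d&=-M^2Wp+M\mathsf b+f_0/(i\al),\label{L3}\\
\mathsf b&=-i\nu h+f_3/(i\al).\label{L4}
\end{align}

\subsection{Scaling}
Fix $y_0\ge0$ and $\ell,m>0$, and put $y=y_0+\ell z$. The system keeps its form under the substitution
\begin{equation}\label{scale}
\begin{gathered}
\hat\al=\ell\al,\quad \hat\nu=\frac\nu{m\ell^2},\quad \hat M=mM,\quad \hat W=\frac Wm,\quad \hat T=T,\quad \hat G=\frac{\ell G}m,\\
\hat\psi=\psi,\quad \hat u=\ell u,\quad \hat p=\frac{\ell p}m,\quad \hat\theta=\ell\theta .
\end{gathered}
\end{equation}
In a rescaled system $U'$ means $W'$, $c_i$ means $-\Im W$, and the viscosity is $\hat\al\hat\nu$. In particular $\Re\lambda/\e$ is multiplied by $\ell^2$. Negligibility always refers to the original $\e$. We measure solutions locally by the $L^2$ norm of
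\[
\mathcal V=\big(\psi,\ u,\ p,\ (|W|+\nu)\theta\big).
\]

\subsection{Inner and outer regions}
Where $W$ stays away from zero, we use the Lagrangian displacement and its canonical energy (compare \cite{FS}). In these variables the Reynolds stress disappears and viscosity has a good sign, up to errors of size $\e$. The outer region can therefore only absorb this energy.

Near the zeros of $W$ we argue by compactness, in the spirit of the limiting absorption principle of \cite{WZZ}. Rescaled solutions converge to solutions of the compressible Rayleigh equation, or of the Orr--Sommerfeld equation for Couette flow. Assumptions (H2)--(H4) rule out the limits that occur, with one exception.

\subsection{The dispersion relation}
The exception is the T--S regime $\al\to0$, $c\to0$, where the Rayleigh equation has the solution $\psi=U$. Matching the wall layer with the far field gives, to leading order,
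\begin{equation}\label{disp}
U'(0)Z=\al/\beta,\qquad \beta^2=1-M^2(1-c)^2,\quad \Re\beta>0,
\end{equation}
where $Z$ is the impedance of the viscous wall layer. For $M<1$ the right side is nearly real, and \eqref{disp} is the T--S dispersion relation. For $M>1$ the wave radiates sound, and the right side approaches the ray $-i\mathbb R_+$. We show that $Z/i$ is a product of two numbers in a closed sector of the right half-plane. Hence $Z$ stays away from that ray, and \eqref{disp} has no solution.

\subsection{Organization}
Section 3 treats the outer region, and Section 4 the critical layer and the wall. Section 5 studies the limit equations. Theorem \ref{thm:res} is proved in Section 6, and the main theorems in Section 7. The appendices contain the facts on the Airy function and a nonlinear energy estimate.

\section{The outer region}

In this section \eqref{lin} is posed on $[0,\infty)$, possibly after rescaling. We assume
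\begin{equation}\label{coef}
T+T^{-1}+M+(1+y)\big(|U'|+|U''|+|G|+|G'|\big)\le C .
\end{equation}
The Lagrangian variables are
\[
\eta=v/D,\qquad \tilde u=u+U'\eta,\qquad \tilde\theta=\theta+G\eta,\qquad \tilde s=s+\rho G\eta .
\]
Let $\chi$ be a smooth nondecreasing function with $\chi(0)=0$ and $\chi=1$ for large $y$. We also allow $\chi\equiv1$ when $y=0$ is the wall.

\begin{proposition}\label{pro:outer}
Let $d_1>0$. Suppose that $\Re\lambda_0=\Re\lambda$, $|\al|\le C|\lambda_0|$, and $|D-\lambda_0|\le(1-d_1)|\lambda_0|$ on the support of $\chi$. If $\Re\lambda/\e$ is large enough, then
\begin{multline*}
\Re\lambda\,\|\chi(\tilde u,v,Mp,\tilde\theta)\|^2+\e\|\chi(\bu,\theta,\nabla\bu,\nabla\theta)\|^2\\
\lesssim\Re\int(\chi^2)'p\,\overline{\lambda_0\eta}\,dy+C\e\|\chi'(\bu,\theta,\eta)\|^2+\frac{C\|f\|^2}{M^2\Re\lambda}.
\end{multline*}
\end{proposition}

\begin{proof}
Put $\tilde\bu=(\tilde u,v)$ and $\boldsymbol\xi=\tilde\bu/D$. Since $\dv\bu=D\dv\boldsymbol\xi$, the system is
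\begin{equation}\label{Lag}
\dv\boldsymbol\xi=M\tilde s-M^2p+\frac{f_0}D,\quad \rho D^2\boldsymbol\xi+\nabla p=\e\dv\Sigma+(f_1,f_2),\quad D\tilde s=\e h+f_3 .
\end{equation}
The function $\varpi=\lambda_0/D$ satisfies $\Re\varpi\gtrsim1$ and $|\varpi|+|\varpi'|\lesssim1$ on the support of $\chi$. Let
\[
E=\|\chi(\tilde u,v,Mp,\tilde\theta)\|^2,\qquad E_1=\|\chi'(\bu,\theta,\eta)\|^2+\|f\|^2/(\Re\lambda)^2 .
\]
The first equation of \eqref{Lag}, the bound $|\al|\lesssim|D|$ and Hardy's inequality give $\|\chi\nabla\eta\|^2+\|\chi\eta/(1+y)\|^2\lesssim E+E_1$. By \eqref{coef}, the differences $\bu-\tilde\bu$ and $\theta-\tilde\theta$ and their gradients, multiplied by $\chi$, obey the same bound.

Test the second equation with $\chi^2\lambda_0\boldsymbol\xi=\chi^2\varpi\tilde\bu$. Since $D-\lambda_0$ is purely imaginary,
\[
\Re(\bar\lambda_0D^2)=\Re\lambda\,(|\lambda_0|^2-|D-\lambda_0|^2).
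\]
Using $(\gamma-1)Mp=\rho\tilde\theta-\tilde s$ and the other two equations, we obtain
\begin{multline*}
\Re\lambda\int\chi^2\Big(\rho(|\lambda_0|^2-|D-\lambda_0|^2)|\boldsymbol\xi|^2+M^2|p|^2+\frac{|\tilde s|^2}{\gamma-1}\Big)+\e\,\mathcal I\\
=\Re\int(\chi^2)'p\,\overline{\lambda_0\eta}+O\big(M^{-1}\|f\|E^{1/2}\big),
\end{multline*}
where
\[
\mathcal I=\Re\int\Sigma:\overline{\nabla(\chi^2\varpi\tilde\bu)}-\frac1{\gamma-1}\Re\int\chi^2\rho\varpi h\,\overline{\tilde\theta}.
\]
The first integral on the left is comparable to $E$. Integrate $\Delta(\kappa\theta)$ by parts; there is no boundary term, because $\chi\eta$ vanishes at $0$. Korn's inequality for $\chi\tilde\bu\in H^1_0$, the bound $\Re\varpi\gtrsim1$ and the first paragraph give
\[
\mathcal I\ge C^{-1}\|\chi\nabla(\tilde\bu,\tilde\theta)\|^2-C(E+E_1).
\]
The term $C\e E$ is absorbed by $\Re\lambda\,E$.
\end{proof}

\subsection{Reduction to the acoustic equations}
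In the rest of this section we consider a sequence with $\al>0$, $\nu\lesssim1$ and $\nu/c_i\to0$. We assume that $f$ is negligible, and that $\al,\nu,M$ lie between two fixed powers of the original $\e$. We also assume that $W_\infty=W(\infty)$ has modulus $\sim1$, and that $|W-W_\infty|\le(1-d_1)|W_\infty|$ on the support of $\chi$.

Take $\lambda_0=i\al W_\infty$. On the set $J_\chi=\{\chi=1\}$ we get
\begin{equation}\label{flux}
c_i\|(\tilde u,v,Mp)\|_{J_\chi}^2+\nu\|(\bu,\theta,\nabla\bu,\nabla\theta)\|_{J_\chi}^2\lesssim\cF,
\end{equation}
where
\[
\cF=\int(\chi^2)'\Im(\overline{W_\infty}\,p\bar\eta)+C\nu\|\chi'(\bu,\theta,\eta)\|^2+\text{a negligible term}.
\]
In particular $\cF\ge0$. Define
\[
\Gamma=\rho W^2,\qquad \eta_1=\eta-\frac{i\nu\omega}\Gamma+\frac{i\nu M(\kappa\theta)'}W .
\]
By \eqref{Lag}, $\eta'=-\tilde u/W-M^2p+M\tilde s+f_0/D$. Insert $\tilde u$ from \eqref{L1} and $\tilde s=\mathsf b/W$ from \eqref{L4}. The second derivatives cancel in $\eta_1'$. With \eqref{L2} and \eqref{flux} we find
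\begin{equation}\label{red}
\begin{gathered}
\Pi'=\al^2(\Gamma\eta_1+r_1),\qquad \eta_1'=(\Gamma^{-1}-M^2)\Pi+r_2,\\
\|(r_1,r_2,\eta_1-\eta,\Pi-p)\|_{J_\chi}^2\lesssim\langle\al\rangle^C\nu\cF .
\end{gathered}
\end{equation}
Next, test \eqref{L1} and \eqref{L4} with cut-off multiples of $u/\overline W$ and $\theta/\overline W$, and use \eqref{flux} for the viscous terms. For bounded intervals $J'\Subset J\subset J_\chi$ this gives
\begin{equation}\label{recover}
\|\mathcal V\|_{J'}^2\lesssim\langle\al\rangle^C\big(\|(\Pi,\eta_1)\|_J^2+\cF\big).
\end{equation}

\begin{lemma}\label{lem:acoustic}
Under these assumptions the following hold. In \textup{(1)} and \textup{(2)} the system is not rescaled.
\begin{enumerate}
\item \textup{(No trapping.)} Assume \textup{(H2)}, $\al\ge1$, and $c\to c_*\in[0,1)$. Let $J_0,J\subset J_\chi$ be compact intervals with $J$ to the right of $J_0$. Then
\[
\|(\Pi,\eta_1)\|_J^2\lesssim\al^C\big(\|(\Pi,\eta_1)\|_{J_0}^2+\cF\big).
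\]
\item \textup{(Radiation.)} Assume $M>1$, $\al\lesssim1$ and $c\to0$. With $\beta$ as in \eqref{disp}, put $R_\pm=\Pi\pm\al W_\infty^2\eta_1/\beta$. Then $\beta\to i\sqrt{M^2-1}$, and for every large fixed $Y$,
\[
|R_+(Y)|\le\tfrac12\min(1,\al)\,|R_-(Y)|+o\big((\al\cF)^{1/2}\big).
\]
\item \textup{(Subsonic tail.)} Assume $\al\lesssim1$, $M\to0$ and $\Re W^2\gtrsim1$ on $J_\chi$. Then for $Y\in J_\chi$,
\[
\|(\Pi,\al\eta_1)\|_{(Y,\infty)}^2\lesssim|\Pi\eta_1|(Y)+\nu\cF .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use a Morawetz-type multiplier. Let $\Gamma_0=\rho(\Re W)^2$. On $J_\chi$ we have $\Re W\gtrsim1$, so (H2) and $|T'|\lesssim U'$ give $\Gamma_0'\gtrsim U'$. Replacing $\Gamma$ by $\Gamma_0$ in \eqref{red} adds $c_iO(\Pi,\eta_1)$ to $r=(r_1,r_2)$. The function $\mathcal H=\al^2\Gamma_0^2|\eta_1|^2+(M^2\Gamma_0-1)|\Pi|^2$ then satisfies
\[
\mathcal H'\ge\Gamma_0'\big(2\al^2\Gamma_0|\eta_1|^2+M^2|\Pi|^2\big)-C\al^2\big(|r|+c_i|(\Pi,\eta_1)|\big)|(\Pi,\eta_1)| .
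\]
By \eqref{flux} and \eqref{red}, $\|(\Pi,\eta_1)\|_{J_\chi}^2\lesssim\al^C\cF/c_i$. Since $\nu\le c_i$, the last term has integral $O(\al^C\cF)$. Now integrate against a cut-off that rises from $0$ to $1$ on $J_0$.

(2) We have $\Im\beta^2=2M^2(1-\Re c)c_i$. This gives the limit of $\beta$, and $\Re\beta\gtrsim c_i$. Since $\Gamma-W_\infty^2=O(1-U)$,
\[
R_\pm'=\pm\al\beta R_\pm+\al(1-U)\,O(R_+,R_-)+\al\,O(r_1,r_2).
\]
Integrate the equation for $R_+$ from $+\infty$, and the equation for $R_-$ from $Y$. Both propagators have modulus at most $e^{-\al\Re\beta|y-y'|}$. By Cauchy--Schwarz, $r$ contributes at most
\[
C\al(\al c_i)^{-1/2}(\nu\cF)^{1/2}=o\big((\al\cF)^{1/2}\big).
\]
The coupling contributes at most $C\al\int_Y^\infty(1-U)\,dy\,\sup_{y\ge Y}|R_\pm|$. Take $Y$ large.

(3) By \eqref{red}, $\Re(\Pi\bar\eta_1)'\ge C^{-1}(\al^2|\eta_1|^2+|\Pi|^2)-C|r|^2$. Integrate over $(Y,\infty)$.
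\end{proof}

\section{The critical layer and the wall}

This section is local. Let $I$ be an open interval, or an interval $[0,L)$ with the wall conditions at $0$. We consider a sequence of systems \eqref{L1}--\eqref{L4} on $I$ with $\nu\to0$. We assume:
\begin{itemize}
\item $W,T,G$ converge in $C^\infty_{\rm loc}$, with $T_*>0$, $W'\ge0$ and $c_i\ge0$;
\item $\al$ and $M$ converge, and $\|f\|\le\al\nu^2$;
\item $W_*$ has at most one zero $y_*$, and this zero is simple.
\end{itemize}
The limit system is
\begin{equation}\label{Ray}
\left\{\begin{aligned}
&\psi'+u+M^2Wp=0,\qquad \rho Wu+Q\psi+p=0,\qquad p'=\al^2\rho W\psi,\\
&q:=(\rho u)'+\al^2\rho\psi-M^2Qp=-\frac{Q'\psi}{W-i0}.
\end{aligned}\right.
\end{equation}

\begin{proposition}\label{pro:local}
Suppose that $\mathcal V$ is bounded in $L^2_{\rm loc}(I)$. Then $\psi$ and $\Pi$ are bounded in $H^1_{\rm loc}$, and a subsequence of $\mathcal V$ converges in $L^2_{\rm loc}$. The limit solves \eqref{Ray}, with $\psi_*=0$ at the wall. If $\psi_*=u_*=0$, then $\mathcal V\to0$.

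If $y_*=0$ is the wall, then in addition $u_*\in H^1$ near $0$ and
\begin{equation}\label{wall}
\Pi(0)=(u_*(0)+o(1))\,Z,
\end{equation}
where $|Z|\gtrsim\nu^{1/3}$ and $|Z+it|\gtrsim|Z|+t$ for all $t\ge0$.
\end{proposition}

\subsection{The Airy type equation}
Put $\delta=\nu^{1/3}$ and $W_\delta=W-i\delta$, so that $\|1/W_\delta\|_J\lesssim\delta^{-1/2}$ on compact intervals $J$. Let $a\gtrsim1$ be bounded in $C^1$. We consider
\begin{equation}\label{Airy}
aW\phi+i\nu\phi''=F+g_0+\nu g_1'\quad\text{on }J .
\end{equation}
If $J$ contains the wall, we impose $\phi(0)=0$ or $i\phi'(0)=g_1(0)$. We assume $\|\phi\|_J\le\nu^{-C}$, and we take $J'\Subset J$ relative to $I$.

\begin{lemma}\label{lem:Airy}
\begin{enumerate}
\item If $F=0$, then $\|W_\delta\phi\|_{J'}+\delta^2\|\phi'\|_{J'}\lesssim\|g_0\|+\nu^{1/2}\|g_1\|+\nu$.
\item Suppose that $F$ is bounded in $H^1$ and $\|g_0\|+\nu^{1/2}\|g_1\|=O(\delta^{1/2})$. Then on $J'$,
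\[
\phi=\frac F{aW_\delta}+e,\qquad \|W_\delta e\|+\|aW\phi-F\|=O(\delta^{1/2}),\qquad \|e\|_{L^1}=O(1).
\]
\item In \textup{(2)}, every $O$ may be replaced by $o$ if $J$ is a small neighborhood of $y_*$ and $F(y_*)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
X=\|W_\delta\phi\|+\nu^{1/2}\big\||W_\delta|^{1/2}\phi'\big\|,\qquad R=\|g_0\|+\nu^{1/2}\big\||W_\delta|^{1/2}g_1\big\| .
\]
Suppose first that $F=0$ and that $\phi$ vanishes near the ends of $J$ other than the wall. Testing with $\phi$ and taking the imaginary part gives $\delta^4\|\phi'\|^2\lesssim RX$.

Next test with $\mathsf m\phi$, where $\mathsf m=W-i|W_\delta|$. Since $\Re(\bar{\mathsf m}W)\ge|W|^2$ and $\Re(-i\bar{\mathsf m})\ge|W_\delta|$, the real part gives
\[
\|W\phi\|^2+\nu\big\||W_\delta|^{1/2}\phi'\big\|^2\lesssim RX+\delta^2\|\phi'\|X .
\]
The set $\{|W|\le\delta\}$ lies in an interval of length $O(\delta)$, so $\delta\|\phi\|\lesssim\|W\phi\|+\delta^2\|\phi'\|$. Hence $X\lesssim R$.

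For general $\phi$, a cut-off adds $C\nu^{1/2}\|\phi\|\le C\delta^{1/2}X$ on a larger interval. Iterating over finitely many nested intervals gives $X\lesssim R+\nu$ on $J'$. This proves (1).

For (2) and (3), note that $e$ solves \eqref{Airy} with $F$ replaced by $0$, $g_0$ by $g_0-i\delta F/W_\delta$, and $g_1$ by $g_1-i(F/(aW_\delta))'$. This increases $R$ by at most $C\delta(\|F/W_\delta\|+\|F\|_{H^1})$. Under the Dirichlet condition we first move $F(0)e^{-y/\delta}$ from $F$ to $g_0$, at a cost $C\delta^{1/2}|F(0)|$. Finally, $\delta\|F/W_\delta\|$ is $O(\delta^{1/2})$. It is $o(\delta^{1/2})$ when $F(y_*)\to0$, because $F$ is equicontinuous.
\end{proof}

\subsection{Proof of Proposition \ref{pro:local}}
We shrink compact intervals finitely many times without mention. Error terms are measured in $L^2$ unless stated otherwise. We absorb $f_1$ in \eqref{L1} by adding $(\nu\al)^{-1}\int^yf_1=O(\nu)$ to $\omega$.

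\smallskip
\emph{Step 1: uniform bounds.} By \eqref{L3}, $\mathsf d$ is bounded. Hence $\psi$ is bounded in $H^1$, and $\Pi-p=O(\nu)$. Put
\[
F_\theta=(\gamma-1)MW\Pi-\rho G\psi,\qquad F_u=-Q\psi-\Pi .
\]
Equations \eqref{L4} and \eqref{L1} are of the form \eqref{Airy}:
\begin{align*}
\rho W\theta+i\nu(\kappa\theta)''&=F_\theta+O(\nu)+\nu\,O(\theta)+\nu\,(O(u))',\\
\rho Wu+i\nu(\mu u)''&=F_u+O(\nu)+\nu\,(O(u,\psi,\theta))' .
\end{align*}
Lemma \ref{lem:Airy}(1) gives first $\|\theta\|\lesssim\delta^{-1}$, and then $\|u'\|\lesssim\delta^{-2}$. So $\nu\omega=O(\delta)$, and \eqref{L2} yields
\begin{equation}\label{Pi}
\|\Pi'\|\lesssim\al^2+\|f\| .
\end{equation}
Thus $F_\theta$ and $F_u$ are bounded in $H^1$. Lemma \ref{lem:Airy}(2) gives
\[
\theta=\frac{F_\theta}{\rho W_\delta}+e_\theta,\qquad u=\frac{F_u}{\rho W_\delta}+e_u,\qquad \mathsf b=\rho W\theta-F_\theta+O(\nu)=O(\delta^{1/2}).
\]
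It follows that $\psi$, $p$ and $(|W|+\nu)\theta$ converge in $L^2$, and that $u$ converges away from $y_*$. The first line of \eqref{Ray} holds in the limit, and it implies the second line away from $y_*$. If $\psi_*=u_*=0$, then $p_*=0$ and $F_\theta\to0$.

It remains to study a neighborhood of $y_*$. Since $F_{u*}/W_*=\rho u_*\in L^2$, we have $F_u(y_*)\to0$. Hence Lemma \ref{lem:Airy}(3) applies to $u$.

\smallskip
\emph{Step 2: the vorticity equation.} Differentiating \eqref{L1} and using \eqref{L2} gives
\[
\frac\rho\mu W\omega+i\nu\omega''=\frac{\mu_1}\mu\rho W\theta-\rho'Wu-Q\mathsf d-Q'\psi+O(\delta).
\]
By Step 1 and \eqref{L3}, this is
\begin{equation}\label{vort}
\frac\rho\mu W\omega+i\nu\omega''=F_\omega+\Big(\frac{\mu_1}\mu-MQ\Big)\mathsf b+o(\delta^{1/2}),
\end{equation}
where
\[
F_\omega=\frac{\mu_1}\mu F_\theta-\frac{\rho'}\rho F_u+M^2QW\Pi-Q'\psi .
\]
Write $\omega=\mu F_\omega/(\rho W_\delta)+e_\omega$. By the definition of $\omega$, the terms in $F_\theta$ and $F_u$ cancel in
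\begin{equation}\label{uprime}
(\rho u)'+\al^2\rho\psi-M^2Q\Pi=-\frac{Q'\psi}{W_\delta}+\frac\rho\mu(e_\omega-\mu_1e_\theta)+o_{L^1}(1).
\end{equation}
Let $y_c$ minimize $|W|$, and let $\mathsf c=(Q'\psi/W')(y_c)$. Hardy's inequality gives
\begin{equation}\label{log}
Q'\psi/W_\delta=\mathsf c\,(\log W_\delta)'+O_{L^2}(1).
\end{equation}

\smallskip
\emph{Step 3: an interior critical layer.} Lemma \ref{lem:Airy}(2) gives $\|W_\delta(e_\theta,e_\omega)\|\lesssim\delta^{1/2}$. By \eqref{uprime} and \eqref{log}, $\rho u+\mathsf c\log W_\delta$ is bounded in $W^{1,1}$. Hence $u$ is compact in $L^2$. To obtain \eqref{Ray}, it suffices to show that $e_\theta$ and $e_\omega$ tend to zero weakly as measures.

If $c_i/\delta\to\infty$, they tend to zero in $L^1$ by Cauchy--Schwarz. So let $c_i/\delta\to\varsigma<\infty$, and put $y=y_c+\delta z$. The functions $\langle z\rangle\delta e_\theta$ and $\langle z\rangle\delta e_\omega$ are bounded in $L^2(dz)$. It is therefore enough to show that the weak limits of $\delta e_\theta$ and $\delta e_\omega$, which are integrable, have integral zero.

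Let $\theta_\sharp,\omega_\sharp\in L^2(\mathbb R)$ be the weak limits of $\delta\theta$ and $\delta\omega$. By \eqref{L4}, $\mathsf b$ tends to $-i\kappa\theta_\sharp''$. With coefficients frozen at $y_*$, we obtain
\[
\rho(W'z-i\varsigma)\theta_\sharp+i\kappa\theta_\sharp''=C_1,\qquad
\frac\rho\mu(W'z-i\varsigma)\omega_\sharp+i\omega_\sharp''=C_2+C_3\theta_\sharp'',
\]
with constants $C_1,C_2,C_3$. For $\tau>0$, the Fourier transform $\hat\theta_\sharp(\tau)=\int e^{-i\tau z}\theta_\sharp\,dz$ satisfies
\[
\rho W'\partial_\tau\hat\theta_\sharp=(\rho\varsigma+\kappa\tau^2)\hat\theta_\sharp .
\]
Being in $L^2$, it vanishes for $\tau>0$. The same argument then applies to $\hat\omega_\sharp$. The transform of $(W'z-i\varsigma-i)^{-1}$ also vanishes for $\tau>0$. So the limits of $\delta e_\theta$ and $\delta e_\omega$ have continuous Fourier transforms that vanish for $\tau>0$, and hence at $\tau=0$.

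\smallskip
\emph{Step 4: the critical layer at the wall.} Now $y_*=0$. Since $\psi(0)=0$ and $W(0)\to0$, both $F_\theta(0)$ and $F_\omega(0)$ tend to zero. By Lemma \ref{lem:Airy}(3), $e_\theta=o_{L^1}(1)$ and $\mathsf b=o(\delta^{1/2})$.

Let $\cA$ be the decaying solution of
\[
\frac\rho\mu(0)\big(W(0)+W'(0)y\big)\cA+i\nu\cA''=0,\qquad \int_0^\infty\cA\,dy=1 .
\]
Put $\mathsf m_1=-\cA'(0)/\cA(0)$ and $\mathsf m_2=\cA(0)$. By Lemma \ref{lem:Romanov} there is $l$ with $\nu^{1/2}\lesssim l\lesssim\delta$ such that
\begin{equation}\label{sector}
|\cA(y)|\lesssim l^{-1}e^{-y/(Cl)},\qquad |\mathsf m_j|\lesssim l^{-1}\lesssim\Re\mathsf m_j\quad(j=1,2).
\end{equation}
Let $B=\omega'(0)/\cA'(0)$. Then $\omega-B\cA$ satisfies the Neumann condition. It solves \eqref{vort} with the additional source $B\,O(y|W(0)|+y^2)\cA$, whose norm is $|B|\,o(\delta^{1/2})$. After division by $1+|B|$, Lemma \ref{lem:Airy}(3) gives
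\[
e_\omega=B\cA+o_{L^1}(1+|B|).
\]
Since $y_c\lesssim|W(0)|$ and $\psi(0)=0$, we have $|\mathsf c|\lesssim|W(0)|^{1/2}$. In particular $\mathsf c\log W_\delta(0)\to0$. Integrating \eqref{uprime} from the wall, where $u=0$, we find
\[
\rho u=\frac\rho\mu(0)\,B+u_1+o_{L^2}(1+|B|),\qquad u_1(0)=0,\quad \|u_1\|_{H^1}\lesssim1 .
\]
Hence $B$ is bounded, $u$ is compact in $L^2$, $u_*\in H^1$, and $B\to\mu(0)u_*(0)$.

At $y=0$, equation \eqref{L1} reads $\Pi(0)=-i\nu B\cA'(0)$. This is \eqref{wall} with
\[
Z=i\nu\mu(0)\,\mathsf m_1\mathsf m_2 .
\]
By \eqref{sector}, $|Z|\gtrsim\delta$ and $|\arg(\mathsf m_1\mathsf m_2)|\le\pi-C^{-1}$. The bounds on $Z$ follow. \qed

\section{The Rayleigh and Orr--Sommerfeld limits}

We now show that the limit problems have only the trivial solution. Away from the zeros of $W$, with $\eta=\psi/W$ and $\Gamma=\rho W^2$, system \eqref{Ray} gives
\begin{equation}\label{peta}
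p'=\al^2\Gamma\eta,\qquad \eta'=(\Gamma^{-1}-M^2)p,\qquad (p\bar\eta)'=\al^2\Gamma|\eta|^2+(\bar\Gamma^{-1}-M^2)|p|^2 .
\end{equation}
If $\psi(y_*)=0$, then $u\in H^1$ near $y_*$ by Hardy's inequality, so $\psi\in C^1$ and $\eta$ is bounded. If also $u(y_*)=0$, Gronwall's inequality shows that the solution vanishes. Thus a solution that vanishes on an interval vanishes identically.

\begin{lemma}\label{lem:Liouville}
Let $\al\ge0$. A solution of \eqref{Ray} with $\psi,p\in H^1_{\rm loc}$ and $u\in L^2_{\rm loc}$ is zero in each of the following cases. In \textup{(1)} and \textup{(2)} the coefficients are the original ones, \textup{(H3)} and \textup{(H4)} hold, and $\psi(0)=0$.
\begin{enumerate}
\item $\Im c>0$, and $p,\al\psi\in L^2(\mathbb R_+)$.
\item $0<c<1$, and $\Im(p\bar\eta)\ge0$ at some point to the right of $y_*$.
\item $W$ is real and has no zeros, $T\sim1$, $\sup M^2\Gamma<1$, and $\psi$ is bounded. The domain is either a half-line with $\psi=0$ at its end, or $\mathbb R$. In the second case, $\al>0$ or $W$ is unbounded.
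\item The domain is $\mathbb R$, $M=0$, $T=1$, $W_\infty\ne0$, and $W'\sim-W''\sim W_\infty-W>0$. Moreover $\psi$ is bounded near $-\infty$, and $p,\al\psi\in L^2$ near $+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\al=0$, then $p=0$ and $\eta$ is constant, hence zero. If $\al>0$, we use an energy of Arnold--Ripa type \cite{Ripa}. With $v=i\al\psi$ and $Dq=-Q'v$, direct computation gives
\begin{gather*}
\Re\lambda\int(\rho|\bu|^2+M^2|p|^2)=-\int Q\Re(u\bar v),\\
\Re\lambda\Big(2\rho M^2\Re(u\bar p)+\frac{|q|^2}{Q'}\Big)=-\Re(\rho u\bar v)' .
\end{gather*}
Multiply the second identity by $U-1$, integrate, and add the first. This yields
\[
\int\Big(\rho|\bu|^2+M^2|p|^2-2(1-U)\rho M^2\Re(u\bar p)+\frac{1-U}{|Q'|}|q|^2\Big)=0 .
\]
The integrand is positive definite by (H4).

(2) Let $\mathcal R=\Im(\rho u\bar\psi)=-\Im(p\bar\eta)$. By \eqref{Ray}, $\mathcal R$ is constant on each side of $y_*$, with jump $-\pi(Q'|\psi|^2/U')(y_*)\ge0$. It is zero on the left and nonpositive on the right. So $\psi(y_*)=0$, and then $p(y_*)=0$. Thus $p\bar\eta$ vanishes at both ends of $(0,y_*)$, where $M^2\Gamma<1$ by (H4). The last identity of \eqref{peta} gives $p=0$ there, and then $\eta=0$.

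(3) Let $X=\Re(p\bar\eta)$. Then $X'\gtrsim|p/W|^2+\al^2|\psi|^2\gtrsim X^2$, because $\psi$ is bounded. Since $X$ does not blow up on the right, $X\le0$. The condition at the left end, or the absence of blow-up on the left, gives $X\ge0$. Hence $p=0$, $\al\psi=0$, and $\psi$ is a multiple of $W$. The multiple is zero in each of the stated cases.

(4) Here $\psi''=(\al^2+W''/(W-i0))\psi$. Near $-\infty$ we have $\Re(W''/W)\gtrsim1$, so $\psi$ decays exponentially there. If $\al=0$, then $p=0$. So $\psi$ is a multiple of $W$ near $-\infty$, and it vanishes.

If $\al>0$, then $\psi\in H^1(\mathbb R)$. Test the equation with $\psi$. The imaginary part gives $\psi=0$ if $c_i>0$, and $\psi(y_*)=0$ if $W$ has a zero. In the remaining cases we test on $(-\infty,y_*)$, or on $\mathbb R$ if there is no zero. There $W''/W>0$, so $\psi=0$.
\end{proof}

The next lemma covers the case in which viscosity survives in the limit.

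\begin{lemma}\label{lem:viscous}
Consider a sequence of systems on $\mathbb R$, or on a half-line with the wall conditions. Suppose that $\nu\to\nu_*>0$, $\al\to1$, $M\to0$ and $f\to0$, and that the coefficients converge with $T_*$ constant and $W_*$ affine. If $\mathcal V$ is bounded in $L^2_{\rm loc}$, then a subsequence converges in $L^2_{\rm loc}$. If the limit has polynomial growth, it is zero.
\end{lemma}

\begin{proof}
By \eqref{L3}, $\mathsf d\to0$, so $\Pi-p\to0$. Equations \eqref{L4}, \eqref{L1} and \eqref{L2} then bound $\theta,u$ in $H^2_{\rm loc}$ and $\Pi$ in $H^1_{\rm loc}$. This gives compactness. In the limit,
\[
u=-\psi',\qquad \omega=\mu(\psi-\psi''),\qquad \omega''=\Big(1+\frac{i\rho W}{\mu\nu}\Big)\omega .
\]
Since $\Re(iW)\ge0$, we have $|\omega|''\ge|\omega|$. On $\mathbb R$, polynomial growth forces $\omega=0$.

On a half-line, say $[0,\infty)$, $\omega$ decays. Suppose that $\omega\ne0$. Then $\omega$ is an exponential, or a multiple of $A(z_0+y/\delta_0)$ with $\Im z_0\le0$ and $\delta_0>0$, in the notation of Appendix \ref{app:Airy}. In both cases $\Omega(y)=\int_y^\infty\omega$ has strictly decreasing modulus. Therefore
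\[
\int_0^\infty e^{-y}\omega\,dy=\Omega(0)-\int_0^\infty e^{-y}\Omega\,dy\ne0 .
\]
But this integral equals $\mu(\psi(0)+\psi'(0))=0$.

So $\omega=0$ in both cases, and then $\psi=u=\Pi=0$. Finally $\theta''=(1+i\rho W/(\kappa\nu))\theta$, which gives $\theta=0$ under either wall condition.
\end{proof}

\section{The resolvent estimate}

This section proves Theorem \ref{thm:res}. Suppose that it fails. Then there is a sequence of nonzero solutions with
\begin{equation}\label{contra}
\e\to0,\qquad \frac{\Re\lambda}{\e|\log\e|^\sigma}\to\infty,\qquad \frac{\|f\|}{\|w\|}\ \text{negligible}.
\end{equation}
For the first assertion of the theorem we have in addition $c\to0$. Assumptions (H3) and (H4) will be used only when $c\not\to0$. By conjugation we may take $\al\ge0$.

\subsection{First reductions}
Testing \eqref{lin} in the energy $\rho|\bu|^2+M^2|p|^2+|s|^2/(\gamma-1)$ gives
\begin{equation}\label{energy}
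\Re\lambda\,\|w\|^2+\e\|\nabla(\bu,\theta)\|^2\lesssim\big(\|(\bu,\theta)\|+\|f\|\big)\|w\| .
\end{equation}
So $\Re\lambda$ is bounded. Proposition \ref{pro:outer}, with $\chi\equiv1$ and $\lambda_0=\lambda+i\al/2$, excludes $\al=0$ and $\liminf|c-\frac12|>\frac12$. Hence
\[
c\to c_*,\qquad \Im c_*\ge0,\qquad |c_*-\tfrac12|\le\tfrac12 .
\]

We claim that $\e\al^2$ is bounded. Let $\varphi'+\al\varphi=p$ with $\varphi(0)=0$. The field $(-i\varphi,\varphi)$ has divergence $p$, and $\al\|\varphi\|+\|\varphi'\|\lesssim\|p\|$. Test the momentum equation with it and use $|D|\lesssim\al$. For $\al\ge1$ this gives
\[
\|p\|\lesssim\|(\bu,\theta)\|+\e\|\nabla\bu\|+\|f\| .
\]
If $\e\al^2\to\infty$, then \eqref{energy} yields $\Re\lambda\|w\|^2\lesssim\|f\|^2$, contrary to \eqref{contra}. We have shown that
\[
\e\lesssim\al\lesssim\e^{-1/2},\qquad c_i\gtrsim\e^{3/2}.
\]

\subsection{Local scales}
Define $Y_1$ by $1-U(Y_1)=|1-c|/2$, and put $k_1=k(Y_1)$. By (H1), $Y_1^{1+\sigma}\lesssim|\log\e|$. Hence
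\begin{equation}\label{k1}
\nu k_1^2/c_i=\e k_1^2/\Re\lambda\to0 .
\end{equation}
To each point $y_0\ge0$ we attach the scaling \eqref{scale} with
\[
\ell=\frac1{\al+k(\min(y_0,Y_1))},\qquad m=|W(y_0)|+\ell U'(y_0)+\frac\nu{\ell^2}.
\]
Let $\cN(y_0)$ be the $L^2$ norm of the rescaled $\mathcal V$ on the part of $\{|z|<1\}$ where $y\ge0$.

We record what (H1) gives, for each fixed $R$ and uniformly in $y_0$. On $|z|\le R$ the rescaled coefficients are bounded in every $C^j$, and $\hat W''$ and $\hat T'$ are $O(\ell\,k(\min(y_0,Y_1)))$. For $y_0>Y_1$ this uses $m\ge|1-c|/2$ and $|U^{(j)}|+|T^{(j)}|\lesssim k_1^j|1-c|$. The numbers $\ell$ and $m$ attached to points with $|z|\le R$ are comparable to those at $y_0$. Also $\hat\al,\hat\nu\le1$, $\hat M\lesssim1$, and
\[
|\hat W(0)|+\hat W'(0)+\hat\nu=1 .
\]
Thus Proposition \ref{pro:local} applies in these scales whenever $\hat\nu\to0$. A bound on $\cN$ gives a bound on $\sup|\psi|$, by \eqref{L3}.

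On $[Y_1,\infty)$ we have $|W-W_\infty|\le|W_\infty|/2$. Rescale at $Y_1$ with $\ell\sim1/k_1$ and $m\sim|1-c|$. Then \eqref{coef} holds, and $\Re\lambda/\e$ remains large by \eqref{k1}. So Proposition \ref{pro:outer} applies, and
\begin{equation}\label{tail}
\|w\|\le\e^{-C}\big(\|w\|_{(0,Y_1+\ell)}+\|f\|\big).
\end{equation}

In each case below we define a supremum $\mathcal S$ of local norms such that $\|w\|\le\e^{-C}(\mathcal S+\|f\|)$. We normalize $\mathcal S=1$, and then $f$ is negligible by \eqref{contra}. We choose points $y_n$ at which at least half of the supremum is attained. We reach a contradiction by showing that the solution rescaled at $y_n$ tends to zero.

\subsection{Short waves: $\al/k_1\to\infty$}
Here $c_i\to0$ and $c_*\in[0,1]$. At any sequence of centers, $\hat\al\to1$, $T_*$ is constant and $W_*$ is affine. If $M_*\ne0$, then $m\gtrsim1$, so $W_*$ is a real constant and $\hat\nu\to0$. If $\hat\nu\not\to0$, then $m\lesssim\e\al\to0$, so $M_*=0$.

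Suppose that the centers $y_n$ lie in a region where $M^2\rho(U-c_*)^2$ stays below a constant less than $1$. Suppose also that $\limsup\cN(y_n+\ell z)\le C$, with $C$ independent of $z$. We claim that $\cN(y_n)\to0$. If $\hat\nu\not\to0$, this is Lemma \ref{lem:viscous}. If $\hat\nu\to0$, then $Q_*'=0$ and $M_*Q_*=0$, and \eqref{Ray} reduces to
\[
\psi'=-(1-M^2\Gamma)u,\qquad u'=-\psi,
\]
with a positive constant $1-M^2\Gamma$. Since $\psi$ is bounded and vanishes at the wall, if there is one, the solution is zero. This proves the claim.

\smallskip
\emph{Case $c_*=1$.} Take $\mathcal S=\sup_{y\ge0}\cN(y)$, which controls $w$ by \eqref{tail}. By (H4) the claim applies at $y_n$, a contradiction.

\smallskip
\emph{Case $c_*<1$.} Let $U(y_*)=c_*$. Choose $y_*<a_0<a_1<\dots<a_4$ such that $M^2\rho(U-c_*)^2<1$ on $[0,a_4]$. If $c_*>0$, this uses (H4). For a large constant $K$, take
\[
\mathcal S=\sup_{0\le y\le a_4}\al^{K(a_3-y)_+}\cN(y).
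\]
Apply Section 3 without rescaling, with $\chi'$ supported in $[a_0,a_1]$. It shows that $\mathcal S$ controls $w$. With $J_0=[a_1,a_2]$, we also have
\[
\cF+\|(\Pi,\eta_1)\|_{J_0}^2\lesssim\al^{C-2K(a_3-a_2)} .
\]
By Lemma \ref{lem:acoustic}(1) and \eqref{recover}, $\cN\to0$ uniformly on $[a_3,a_4]$ if $K$ is large. Therefore $y_n\le a_3$.

Divide the solution by $\cN(y_n)$. This number is at least $\frac12\al^{-Ka_3}\ge\e^C$, so $f$ stays negligible. The weight is asymptotically constant on the scale $\ell\sim1/\al$. Hence the claim applies, again a contradiction.

\subsection{Long and moderate waves: $\al\lesssim k_1$}
By \eqref{k1} and $m\ge c_i$, we now have $\hat\nu\to0$ at every center. Put $\ell_1=\ell(Y_1)\sim1/k_1$ and
\[
\mathcal S=\sup_{0\le y\le Y_1+2\ell_1}\cN(y),
\]
which controls $w$ by \eqref{tail}. In the scale attached to $Y_1$, let $\chi$ rise on $0\le z\le1$. Then $\cF\lesssim1$. By \eqref{red}, Gronwall's inequality and \eqref{recover}, $\mathcal V$ is bounded on compact subsets of $z\ge0$. Moreover $(\Pi,\eta_1)$ converges to $(p_*,\eta_*)$ locally uniformly on $z\ge1$.

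In Cases 1--4 we have $c_*\ne1$. Then $Y_1$ and $\al$ are bounded, and we use the original variables. Proposition \ref{pro:local} gives a \emph{nonzero} solution of \eqref{Ray} on $[0,\infty)$ with $\psi_*(0)=0$.

\smallskip
\emph{Case 1: $\Im c_*>0$.} By \eqref{flux}, $p_*,\al_*\psi_*\in L^2$. This contradicts Lemma \ref{lem:Liouville}(1).

\smallskip
\emph{Case 2: $0<c_*<1$.} Since $\cF\ge0$, we get $\int(\chi^2)'\Im(p_*\bar\eta_*)\ge0$. This contradicts Lemma \ref{lem:Liouville}(2).

\smallskip
\emph{Case 3: $c_*=0$, $\al_*>0$.} The function $\Im(p_*\bar\eta_*)=-\Im(\rho u_*\bar\psi_*)$ is constant by \eqref{peta}. It is zero, because $u_*\in H^1$ near the wall. Since $\beta_*$ is purely imaginary, $|R_{+*}|=|R_{-*}|$. Lemma \ref{lem:acoustic}(2) then forces $R_{\pm*}(Y)=0$. So the limit is zero, a contradiction.

\smallskip
\emph{Case 4: $c_*=0$, $\al_*=0$.} This is the T--S regime. By \eqref{Ray}, $p_*$ is constant, and it vanishes at the wall. So $\eta_*=\eta_0$ is a nonzero constant, and $u_*=-\eta_0U'$. From \eqref{wall} and \eqref{Pi}, locally uniformly in $y$,
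\[
\Pi(y)=-\eta_0U'(0)Z+o(|Z|+\al).
\]
Since $\nu\lesssim|Z|$ and $p-\Pi=O(\nu)$, it follows that $\cF\lesssim|Z|+\al$ and $|R_-(Y)|\lesssim|Z|+\al$. Lemma \ref{lem:acoustic}(2) now gives $R_+(Y)=o(|Z|+\al)$. On the other hand, by the definition of $R_+$,
\[
R_+(Y)=-\eta_0\Big(U'(0)Z+\frac{i\al}{\sqrt{M^2-1}}\Big)+o(|Z|+\al).
\]
By Proposition \ref{pro:local}, the bracket has modulus $\gtrsim|Z|+\al$. This is a contradiction.

\smallskip
In the two remaining cases $c_*=1$, so $Y_1\to\infty$.

\smallskip
\emph{Case 5: $(Y_1-y_n)/\ell_1\to\infty$.} By (H1), $(1-U(y_n))/|1-c|\to\infty$. Rescale at $y_n$. The limit $W_*$ is real and negative, $\psi_*$ is bounded, and $\sup M_*^2\Gamma_*<1$ by (H4). If the limit domain is $\mathbb R$ and $\al_*=0$, then $\ell k(y_n)\to1$ and $y_n\to\infty$. In that case $W_*'\sim-W_*$, so $W_*$ is unbounded. Lemma \ref{lem:Liouville}(3) shows that the limit is zero, a contradiction.

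\smallskip
\emph{Case 6: $|Y_1-y_n|\lesssim\ell_1$.} Rescale at $Y_1$. The limit is nonzero, $M_*=0$, $T_*=1$, and $\psi_*$ is bounded near $-\infty$. By (H1) and (H3), $W_*$ is as in Lemma \ref{lem:Liouville}(4). If $\Im W_*<0$, then \eqref{flux} and $p_*=-W_*\tilde u_*$ show that $p_*,\al_*\psi_*\in L^2$ near $+\infty$. If $W_*$ is real, the same follows from Lemma \ref{lem:acoustic}(3). Hence the limit is zero, a contradiction.

\smallskip
All cases are excluded, and Theorem \ref{thm:res} is proved. \qed

\section{Proof of Theorems \ref{thm:main}--\ref{thm:Blasius}}

\subsection{The linear estimates}
For fixed $\e$ and $\al$, let $L_\al$ be the closure in $L^2$ of the linearized operator in the variables of Section 2. By the computation giving \eqref{energy}, $L_\al-C$ is dissipative in the energy norm, with $C$ independent of $\e$ and $\al$.

For large real $\lambda$ and data in $H^1$, solve the continuity equation for the density and substitute the result into the other equations. What remains is a coercive elliptic system for $(\bu,\theta)$. So $\lambda-L_\al$ has dense range. By the Lumer--Phillips theorem, $L_\al$ generates a semigroup with $\|e^{tL_\al}\|\lesssim e^{Ct}$.

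The estimate of Theorem \ref{thm:res} extends to the closure. Its first assertion gives Theorem \ref{thm:TS}. Under (H1)--(H4), the continuity method shows that the half-plane $\Re\lambda\ge\e\Lambda_\e$ lies in the resolvent set, and the resolvent has norm at most $C\e^{-N}$ there.

Let $w(t)=e^{tL_\al}w_0$, and let $\chi(t)$ rise from $0$ to $1$ on $[0,1]$. Apply the Paley--Wiener theorem to $(\partial_t-L_\al)(\chi w)=\chi'w$. This gives
\[
\int_1^\infty e^{-2\e\Lambda_\e t}\|w(t)\|^2dt\lesssim\e^{-2N}\|w_0\|^2 .
\]
Since $\|w(t)\|^2\lesssim\int_{t-1}^t\|w\|^2$, we obtain $\|e^{tL_\al}\|\lesssim\e^{-N}e^{\e\Lambda_\e t}$, uniformly in $\al$. Plancherel's theorem in $x$ and a return to the original time give Theorem \ref{thm:main}(1), after increasing $N$.

\subsection{The nonlinear estimate}
For fixed $\e$, the classical iteration \cite{MN,VZ} gives a unique local strong solution. It is continuous with values in $H^2$, and the perturbations of velocity and temperature lie in $L^2_tH^3$. It continues as long as $\|w\|_{H^2}$ stays small. The perturbation satisfies
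\[
\partial_tw-\mathcal L_\e w=\mathcal Q(w),\qquad \|\mathcal Q(w)\|_{L^2}\le\e^{-C}\|w\|_{H^2}^2 .
\]
Let $X(t)=\sup_{t'\le t}e^{-\Lambda_\e t'}\|w(t')\|_{H^2}$, where we may assume $\Lambda_\e\ge1$. Duhamel's formula, part (1) of the theorem and Lemma \ref{lem:damping} give an exponent $N_1$ such that
\[
X(t)\le\e^{-N_1}\big(\|w_0\|_{H^2}+e^{\Lambda_\e t}X(t)^2\big)
\]
as long as $\|w\|_{H^2}\le\e^{N_1}$. Take $N\ge N_1+1$. If $X(t)\le\e^{-N}\|w_0\|_{H^2}$ and $t\le t_*$, then $e^{\Lambda_\e t}X(t)\le\e^N$. Hence $X(t)\le2\e^{-N_1}\|w_0\|_{H^2}$. A continuity argument proves Theorem \ref{thm:main}(2). \qed

\subsection{The Blasius profile}
Put $b_1=1+b-T_w$, so that $T=T_w+b_1U-bU^2$ and $T_U=b_1-2bU$. Since $T$ is concave in $U$, we have $T\ge T_w(1-U)+U>0$.

From $\mathsf f''=\mathsf f''(0)\exp(-\int_0^\xi\mathsf f)$ and $\mathsf f/\xi\to1$ we get (H1) with $\sigma=1$. Also
\[
2T-UT_U=2T_w+b_1U\ge\min(2T_w,\,T_w+1+b),
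\]
which is (H2). This proves the first assertion of Theorem \ref{thm:Blasius}.

Now let $1<M^2<T_w<1+b-b^2$. Then $T\ge1$, $b_1>b^2$, and (H4) holds. Put $s_0=\mathsf f''(0)$. Since $\mathsf f\le s_0\xi^2/2$,
\[
1=\int_0^\infty\mathsf f''\ge s_0^{2/3}\int_0^\infty e^{-t^3/6}dt>1.62\,s_0^{2/3}.
\]
Hence $\mathsf f''\le s_0<\frac12$. It follows that $(\mathsf f'^2)'\le\mathsf f'$, so $\mathsf f\ge U^2$. Since $\rho U'=\mathsf f''/T^2$,
\[
-\partial_\xi\log(\rho U')=\mathsf f+2T_U\mathsf f''/T .
\]
The right side is positive where $T_U>0$. Where $T_U\le0$, it is at least
\[
U^2+T_U=(U-b)^2+b_1-b^2>0 .
\]
It is asymptotic to $\xi$ at infinity. This proves (H3). \qed

\smallskip
The examples of Remark \ref{rem:examples} are checked in the same way. In the first, $\rho U'=1-U$. In the second, $-(\log\rho U')'=1-2bU(1-U)/T\ge1/T$ and $T\ge(1+b)(1-U)^2$.

\appendix
\section{Some estimates on the Airy function}\label{app:Airy}

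Let $A(z)=\operatorname{Ai}(e^{i\pi/6}z)$, so that $A''=izA$, and let $\Phi(z)=\int_0^\infty A(z+t)\,dt$. We use the following result of Romanov \cite{Rom}, in the form of \cite[Lemmas 8.1 and 8.2]{CLWZ}. \emph{For $\Im z\le0$, the function $\Phi$ has no zeros, and}
\begin{equation}\label{Rom}
|A/\Phi|\lesssim\langle z\rangle^{1/2}\lesssim\Re(A/\Phi).
\end{equation}
In particular $|\Phi(z+t)|$ is strictly decreasing in $t\in\mathbb R$.

\begin{lemma}\label{lem:Romanov}
The function $\cA$ of Section 4 satisfies \eqref{sector}, with $\nu^{1/2}\lesssim l\lesssim\delta$.
\end{lemma}

\begin{proof}
For $\Im z\le0$,
\[
-\Re(A'\bar A)(z)=\int_0^\infty\big(|A'|^2-\Im z\,|A|^2\big)(z+t)\,dt>0 .
\]
As $|z|\to\infty$ in this half-plane, $-A'/A=(1+o(1))e^{i\pi/4}z^{1/2}$ with $-\pi\le\arg z\le0$. Hence \eqref{Rom} also holds with $-A'/A$ in place of $A/\Phi$. Since $\int_0^t\langle z+t'\rangle^{1/2}dt'\gtrsim t\langle z\rangle^{1/2}$, we obtain
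\[
|A(z+t)|\le|A(z)|\,e^{-t\langle z\rangle^{1/2}/C},\qquad t\ge0 .
\]
Now $\cA(y)=A(z_0+y/\delta_0)/(\delta_0\Phi(z_0))$, where
\[
\delta_0^3=\frac{\nu\mu}{\rho W'}(0),\qquad z_0=\frac{W(0)}{\delta_0W'(0)},\qquad \Im z_0\le0 .
\]
Take $l=\delta_0\langle z_0\rangle^{-1/2}$.
\end{proof}

\section{A nonlinear damping estimate}

The last lemma bounds the $H^2$ norm by the $L^2$ norm without exponential growth. Its proof follows the scheme of Matsumura and Nishida \cite{MN}.

\begin{lemma}\label{lem:damping}
There is $C$ such that, if $\e$ is small and $\|w\|_{H^2}\le\e^C$ on $[0,t]$, then
\[
\|w(t)\|_{H^2}\le\e^{-C}\Big(\|w_0\|_{H^2}+\sup_{t'\le t}\|w(t')\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
Divide $t,x,y$ by $\e^2$. This changes norms only by powers of $\e$. The viscosity becomes of order one, and all derivatives of the basic flow become $O(\e)$. Write $w=(\rho_1,\bu,\vartheta)$ and $\dot\rho_1=(\partial_t+\mathbf V\cdot\nabla)\rho_1$. Solving each equation for its time derivative, we get
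\begin{align*}
&\dot\rho_1+\rho\dv\bu=g_0,\\
&\rho(\partial_t+U\partial_x)\bu-\mu\Delta\bu-\zeta\nabla\dv\bu+\gamma^{-1}M^{-2}(T\nabla\rho_1+\rho\nabla\vartheta)=\mathbf g,\\
&\rho(\partial_t+U\partial_x)\vartheta-\gamma\kappa\Delta\vartheta+(\gamma-1)\dv\bu=g_3 .
\end{align*}
The coefficients are evaluated at the basic flow, and the right sides contain no time derivatives. Put
\[
\mathcal D=\|\rho_1\|_{H^2}^2+\|(\bu,\vartheta)\|_{H^3}^2+\|w_t\|_{H^1}^2,\qquad \e_1=\e+\|w\|_{H^2}.
\]
The embedding $H^2\subset L^\infty\cap W^{1,4}$ gives $\|g_0\|_{H^2}+\|(\mathbf g,g_3)\|_{H^1}\lesssim\e_1\mathcal D^{1/2}$. Every commutator below, with the coefficients or with $\bu\cdot\nabla$, contributes $O(\e_1\mathcal D)$.

\emph{Tangential derivatives.} For $\mathcal Z\in\{1,\partial_t,\partial_x,\partial_x^2\}$, apply $\mathcal Z$ and test the three equations with
\[
\frac{T^2}{\gamma M^2}\mathcal Z\rho_1,\qquad \mathcal Z\bu,\qquad \frac{\rho}{\gamma(\gamma-1)M^2}\mathcal Z\vartheta .
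\]
We integrate by parts once in the top-order terms of $\mathcal Z\mathbf g$ and $\mathcal Zg_3$. This gives
\[
\mathcal E_1'+\mathcal D_1\lesssim\e_1\mathcal D,\qquad \mathcal E_1\sim\sum_{\mathcal Z}\|\mathcal Zw\|^2,\qquad \mathcal D_1=\sum_{\mathcal Z}\|\nabla\mathcal Z(\bu,\vartheta)\|^2 .
\]

\emph{Normal derivatives.} The continuity equation and the equation for $v$ give
\[
T(\mu+\zeta)\partial_y\dot\rho_1+\frac{T\partial_y\rho_1}{\gamma M^2}
=-\rho(v_t+Uv_x)-\frac{\rho\vartheta_y}{\gamma M^2}+\mu\partial_x(v_x-u_y)+O_{H^1}(\e_1\mathcal D^{1/2}).
\]
Apply $\partial_x$ and test with $\partial_{xy}\rho_1$. With $\mathcal E_2\sim\|\partial_{xy}\rho_1\|^2$ we obtain
\[
\mathcal E_2'+\|\partial_{xy}\rho_1\|^2+\|\nabla\dv\bu_x\|^2\lesssim\mathcal D_1+\e_1\mathcal D .
\]
The Stokes estimate in the half-plane, applied to $\bu_x$, gives
\[
\mathcal D_2:=\|\nabla^2\bu_x\|^2+\|\nabla\partial_x\rho_1\|^2\lesssim\mathcal D_1+\|\nabla\dv\bu_x\|^2+\e_1\mathcal D .
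\]
Next apply $\partial_y$ instead of $\partial_x$ and test with $\partial_y^2\rho_1$. With $\mathcal E_3\sim\|\partial_y^2\rho_1\|^2$,
\[
\mathcal E_3'+\|\partial_y^2\rho_1\|^2\lesssim\mathcal D_1+\mathcal D_2+\|\vartheta\|_{H^2}^2+\e_1\mathcal D .
\]

\emph{Conclusion.} The parabolic equations, differentiated once, bound the remaining third derivatives of $\bu$ and $\vartheta$. The equations themselves bound $\|w_t\|_{H^1}$. Lower-order terms are handled by interpolation. For $K$ large and $\e_1$ small, $\mathcal E=K^2\mathcal E_1+K\mathcal E_2+\mathcal E_3$ therefore satisfies
\[
\mathcal E'+C^{-1}\mathcal D\le C\|w\|_{L^2}^2 .
\]
The equations and elliptic regularity give $\mathcal E\sim\|w\|_{H^2}^2\le\mathcal D$. Gronwall's inequality completes the proof.
\end{proof}

\end{document}
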